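\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbf R}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[On P\'olya's inequality for the scattering phase]
{On P\'olya's inequality for the scattering phase\\ of a rough wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^2$ be an open set with connected complement which coincides with a half--plane outside a bounded set. Let $\xi$ be the scattering phase of the Dirichlet Laplacian on $\Omega$. We prove that
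$$\xi(E)\geq \frac{A\,E}{4\pi}\quad\hbox{for a.e. } E>0,$$
where $A$ is the net area removed from the half--plane. The constant is the one in Weyl's law, and the boundary may be arbitrarily rough. Thus a deformation of a straight wall that preserves the area does not increase the number of states below any energy. For a connected obstacle in the whole plane, periodic with period $\ell$ and of area $A$ per period, we obtain the two--term bound
$$\xi(E)\geq \frac{A\,E}{4\pi}+\frac{\ell\sqrt E}{2\pi}$$
per period, in the sense of measures. A flat slab attains it at every energy. The main tool is a multiplier identity for the outgoing resolvent, built from the unilateral shift.
\end{abstract}

\maketitle

We consider the Dirichlet Laplacian on deformations of the half--plane
$$\HH\equiv\{x\in\R^2 : x_2>0\}.$$
For an open set $D\subset \R^2$, let $H_D$ be the operator $-\Delta$ with form domain $H^1_0(D)$. Let $p_D(t,x)$ be the diagonal of its heat kernel, extended by zero outside $D$.

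Suppose that $\Omega$ is open and that the symmetric difference of $\Omega$ and $\HH$ is bounded. Krein's spectral shift function $\xi_\Omega$ of the pair $(H_\Omega,H_\HH)$ is determined almost everywhere by
\begin{equation}\label{defxi}
Z_\Omega(t)\equiv\frac1t\int (p_\HH-p_\Omega)(t,x)\,dx=\int_0^\infty e^{-tE}\xi_\Omega(E)\,dE,\qquad t=1,2,\dots
\end{equation}
(see Appendix II). It counts the states below the energy $E$ that the deformation removes. It is called the scattering phase because of the Birman--Krein formula $\det S(E)=e^{-2\pi i\xi_\Omega(E)}$, where $S$ is the scattering matrix (see \cite{ya}). The value predicted by the volume in phase space is
\begin{equation}\label{weyl}
\frac{A(\Omega)E}{4\pi},\qquad A(\Omega)\equiv |\HH\setminus\Omega|-|\Omega\setminus\HH|.
\end{equation}

For a bounded domain, P\'olya conjectured that the number of Dirichlet eigenvalues below $E$ never exceeds its phase space value. He proved this for domains that tile the plane \cite{po}. Certain product domains were treated in \cite{la}, and balls in \cite{flps}. After one integration in the energy, the inequality holds for all domains \cite{be}, \cite{ly}.

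For the scattering phase the available results are of a different nature. Monotonicity properties of the phase of a star--shaped obstacle are studied in \cite{hr} and \cite{lp}. Weyl asymptotics as $E\to\infty$ are proved in \cite{jk} and \cite{me}, and in \cite{pa} for conical ends. The relation with the interior eigenvalues is the subject of \cite{ep}. The papers \cite{flls1} and \cite{flls2} give phase space lower bounds for the energy cost of a hole in a Fermi sea, which is a quantity integrated in $E$. The computations in \cite{gmwz} show that Weyl's law for the phase is accurate already at low energy.

Our aim is to solve the analogue of P\'olya's problem for a deformed half--plane, that is, to show that \eqref{weyl} is a lower bound at each fixed energy. We know of no earlier bound of this kind, with the Weyl constant, for scatterers of general shape. We begin with an obstacle attached to the wall.

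\begin{thm}\label{main}
Let $K\subset\overline\HH$ be a compact set such that $K\cup\partial\HH$ is connected. Then
\begin{equation}\label{polya}
\xi_{\HH\setminus K}(E)\geq \frac{|K|\,E}{4\pi}\quad\hbox{for a.e. } E>0 .
\end{equation}
\end{thm}

\begin{remark}
If $|K|>0$, the constant cannot be increased. Indeed \eqref{fk} and \eqref{loc} below give $t^2Z_{\HH\setminus K}(t)\to |K|/4\pi$ as $t\to0$, and for these sets \eqref{defxi} holds for all $t>0$ by proposition \ref{rank}.
\end{remark}

\begin{remark}
Let $\OO\subset\R^2$ be a connected compact obstacle, symmetric with respect to $\partial\HH$. On functions that are odd in $x_2$, the operator $H_{\R^2\setminus\OO}$ is unitarily equivalent to $H_{\HH\setminus \OO}$. Hence the odd waves contribute at least $|\OO|E/8\pi$ to the scattering phase of $\OO$.
\end{remark}

The next result concerns periodic walls. Given $\ell>0$, we put $\Pi\equiv\{|x_1|<\ell/2\}$, and we call a set periodic if it is invariant under the translation by $(\ell,0)$.

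\begin{thm}\label{per}
Let $\Omega$ be a periodic open set with connected complement, such that $\{x_2>R\}\subset\Omega\subset\{x_2>-R\}$ for some $R>0$. Let $A\equiv\int_\Pi(\chi_\HH-\chi_\Omega)\,dx$. Then
$$\frac1t\int_\Pi (p_\HH-p_\Omega)(t,x)\,dx=\int_{[0,\infty)}e^{-tE}\,d\mu(E)\qquad\forall t>0,$$
where the signed measure $\mu$ (the spectral shift per period) satisfies
$$d\mu\geq \frac{A\,E}{4\pi}\,dE.$$
Equality holds if $\Omega$ is a translate of $\HH$.
\end{thm}

\begin{cor}\label{grating}
Let $\OO\subset\R^2$ be a nonempty, closed, connected, periodic set contained in a horizontal strip. Then $t^{-1}\int_\Pi(p_{\R^2}-p_{\R^2\setminus\OO})\,dx$ is the Laplace transform of a measure $\mu$ such that
$$d\mu\geq\Big(\frac{|\OO\cap\Pi|\,E}{4\pi}+\frac{\ell\sqrt E}{2\pi}\Big)dE .$$
Equality holds if $\OO$ is a horizontal strip.
\end{cor}

From theorem \ref{per} we deduce the general form of \eqref{polya}, where the wall may be moved in both directions.

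\begin{thm}\label{gen}
Let $\Omega\subset\R^2$ be an open set with connected complement, whose symmetric difference with $\HH$ is bounded. Then
$$\xi_\Omega(E)\geq\frac{A(\Omega)\,E}{4\pi}\quad\hbox{for a.e. } E>0.$$
In particular $\xi_\Omega\geq0$ a.e. whenever $A(\Omega)=0$.
\end{thm}

\begin{remark}
The last assertion is an isoperimetric property of the straight wall which holds separately at each energy. It does not follow from domain monotonicity, since in general neither of $\Omega$ and $\HH$ contains the other.
\end{remark}

\begin{remark}
The set $\Omega$ need not be connected. Take $\Omega=\HH\cup\omega$, where $\omega$ is a bounded simply connected domain with closure in $\{x_2<0\}$. Then $-\xi_\Omega$ is the counting function of $H_\omega$, and theorem \ref{gen} reduces to P\'olya's inequality for $\omega$. We claim no priority for this special case. Our subject is the continuous spectrum, where one has to bound the difference of two infinite counting functions.
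\end{remark}

\begin{remark}
We do not prove the corresponding inequality for a bounded obstacle in the whole plane. Our multipliers must be joined to infinity inside the complement of the domain, and this is where connectedness is used. We also leave open the Neumann condition and the higher dimensions.
\end{remark}

The proof compares $H_{\HH\setminus K}$ with finite rank perturbations of $H_\HH$ supported in $K$. These are chosen so that the outgoing resolvent equals a triangular matrix minus a nonnegative one. The phase of the triangular matrix is then read off from the trace of its imaginary part, as in the theory of Volterra operators \cite{gk}. Two other classical ideas enter the construction. One is that a commutator of Toeplitz operators measures an area \cite{bs}, \cite{hh}. The other is the use of first order planar systems whose coefficient is the shift on $\ell^2$, familiar from tomography \cite{abk}.

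\vspace{0.1cm}

{\bf Notation.}

\noindent Scalar products are antilinear in the first variable. We write $H\equiv H_\HH$. If $D$ is bounded, $N_D(E)$ is the number of eigenvalues of $H_D$ below $E$.

\noindent A matrix or bounded operator $M$ is called dissipative if $\im M\equiv(M-M^*)/2i\geq0$. For an invertible dissipative matrix with eigenvalues $\lambda_j$, repeated according to algebraic multiplicity, we put
$$\Phi(M)\equiv\sum_j\arg\lambda_j,\qquad \arg\lambda_j\in[0,\pi].$$
The properties of $\Phi$ that we need are collected in Appendix I. The Hilbert--Schmidt norm is $\|\cdot\|_2$.

\noindent We denote by $\LL$ the class of finite functions on $(0,\infty)$ that are Laplace transforms of nonnegative measures on $[0,\infty)$.

\section{On the comparison with finite rank perturbations}

We first recall three standard facts. By the Feynman--Kac formula \cite{si},
\begin{equation}\label{fk}
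p_D(t,x)=\frac1{4\pi t}\,{\mathbf P}\big(\hbox{the Brownian loop of duration $t$ based at $x$ stays in $D$}\big).
\end{equation}
Consequently, if $D$ and $D'$ coincide in the disc of centre $x$ and radius $r$, then
\begin{equation}\label{loc}
|p_D(t,x)-p_{D'}(t,x)|\leq Ct^{-1}e^{-cr^2/t}.
\end{equation}

Next, a finite pointwise limit of functions in $\LL$ belongs to $\LL$, and the corresponding measures converge vaguely (\cite[XIII.1]{fe}).

Finally, a finite signed measure on $[0,\infty)$ is determined by its integrals against $e^{-nE}$, $n=0,1,\dots$. In view of \eqref{defxi}, this gives
\begin{equation}\label{crit}
Z_\Omega(t)-\frac{A}{4\pi t^2}\in\LL\quad\Longrightarrow\quad \xi_\Omega(E)\geq\frac{AE}{4\pi}\ \hbox{ a.e.}
\end{equation}

Given $\sigma_1,\dots,\sigma_n\in L^2(\HH)$, we introduce the matrix
$$G(z)\equiv\big(\la\sigma_i,(H-z)^{-1}\sigma_j\ra\big)_{i,j},\qquad \im z>0 .$$
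For $c\in{\mathbf C}^n$ and $\sigma=\sum c_j\sigma_j$ we have $\im\la c,G(z)c\ra=\im z\,\|(H-z)^{-1}\sigma\|^2$. It follows that
\begin{equation}\label{inv}
\beta+G(z)+D\ \hbox{ is dissipative and invertible for all }\beta>0,\ D\geq0 .
\end{equation}
Indeed, if $c$ is in the kernel, then $\sigma=0$. Hence $G(z)c=0$ and $(\beta+D)c=0$, so that $c=0$.

\begin{prop}\label{rank}
Let $K\subset\overline\HH$ be compact and $\Omega=\HH\setminus K$. Then \eqref{defxi} holds for all $t>0$. Moreover, if $\sigma_1,\dots,\sigma_n$ vanish outside $K$ and $\beta>0$, then
\begin{equation}\label{rankineq}
\pi\,\xi_\Omega(E)\geq\lim_{\epsilon\to0^+}\Phi\big(\beta+G(E+i\epsilon)\big)\quad\hbox{for a.e. }E>0 .
\end{equation}
\end{prop}

\noindent{\bf Proof.}
For large $L$ put $B_L=(-L,L)\times(0,L)$ and $\xi_L=N_{B_L}-N_{B_L\setminus K}\geq0$. The Laplace transform of $\xi_L$ is $t^{-1}\int(p_{B_L}-p_{B_L\setminus K})\,dx$. By \eqref{fk} it increases to $Z_\Omega(t)$, which is finite by \eqref{loc}. Thus $\xi_L\,dE$ converges vaguely to a measure with Laplace transform $Z_\Omega$. By uniqueness this measure is $\xi_\Omega\,dE$, and the first assertion follows.

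Let $N_L'$ be the counting function of $H_{B_L}+\beta^{-1}\sum_j\la\sigma_j,\cdot\ra\sigma_j$, and let $\eta_L=N_{B_L}-N'_L$. The perturbation is nonnegative, has rank at most $n$, and vanishes on $H^1_0(B_L\setminus K)$. The min--max principle gives
$$0\leq\eta_L\leq n,\qquad \eta_L\leq\xi_L .$$
Define $G_L$ as $G$, with $H_{B_L}$ in place of $H$. Krein's formula (\cite[Chapter 8]{ya}) reads
$$\det\big(1+\beta^{-1}G_L(z)\big)=\exp\int\frac{\eta_L(E)}{E-z}\,dE .$$
It implies
\begin{equation}\label{poisson}
\Phi(\beta+G_L(z))=\im\int\frac{\eta_L(E)}{E-z}\,dE,
\end{equation}
because the two sides are continuous for $\im z>0$, agree modulo $2\pi$, and tend to zero as $z\to i\infty$.

By monotone convergence of forms, $G_L(z)\to G(z)$. Let $\eta$ be a weak--$*$ limit point of $\eta_L$ in $L^\infty$. Then $\eta\leq\xi_\Omega$ a.e., and \eqref{poisson} holds with $G,\eta$ in place of $G_L,\eta_L$. Fatou's theorem on Poisson integrals now gives \eqref{rankineq}.

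\hfill$\Box$

\section{On a multiplier identity for the outgoing resolvent}

In this section the energy is $E=1$. Let $T$ be the shift on $\ell^2=\ell^2(\{0,1,2,\dots\})$, that is, $T(p_0,p_1,\dots)=(0,p_0,p_1,\dots)$. Let $e=(1,0,0,\dots)$, and let $P$ be the orthogonal projection onto $e$. Put
$$X_1\equiv\frac{T+T^*}2,\qquad X_2\equiv\frac{T-T^*}{2i},\qquad \nabla_j\equiv\partial_j-iX_j .$$
The operators $X_j$ are self--adjoint. Since $[T^*,T]=P$, we have
\begin{equation}\label{comm}
[X_1,X_2]=\frac1{2i}P,\qquad[\nabla_1,\nabla_2]=\frac i2P .
\end{equation}

We say that a pair $J=(J_1,J_2)$ of functions in $C_c^\infty(\overline\HH;\ell^2)$ is \emph{admissible} if
\begin{equation}\label{adm}
\nabla_1J_2-\nabla_2J_1=Fe
\end{equation}
for a scalar function $F$. These functions need not vanish on $\partial\HH$. With an admissible pair we associate the multiplier
\begin{equ ation*}\end{equation*}
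\begin{equation}\label{sigma}
\sigma\equiv(\partial_1+i\partial_2)F-\frac i2\la e,J_1+iJ_2\ra\in C_c^\infty(\overline\HH)
\end{equation}
and the complex number
\begin{equation}\label{M}
\MM(J)\equiv\int_\HH|F|^2\,dx+\im\int_\HH\la J_1,J_2\ra\,dx+\frac i2\int_\R\la Y(x_1),J_1(x_1,0)\ra\,dx_1 .
\end{equation}
Here
$$Y(x_1)\equiv\int_{-\infty}^{x_1}e^{i(x_1-s)X_1}J_1(s,0)\,ds$$
is the solution of $\nabla_1Y=J_1(\cdot,0)$ that vanishes near $-\infty$.

\begin{prop}\label{key}
Let $J$ be admissible. Then the limit
$$\Gamma(J)\equiv\lim_{z\to1,\ \im z>0}\la\sigma,(H-z)^{-1}\sigma\ra$$
exists, and $\MM(J)-\Gamma(J)$ is real and nonnegative.
\end{prop}

We need two lemmas. The first one allows us to assume that $J_2=0$.

\begin{lem}\label{gauge}
Let $J$ be admissible and $\eta\in C_c^\infty(\overline\HH;\ell^2)$. Then the pair $(J_1+\nabla_1\eta,J_2+\nabla_2\eta)$ is admissible and has the same $\sigma$ and the same $\MM$ as $J$.
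\end{lem}

\noindent{\bf Proof.}
Put $\eta_0=\la e,\eta\ra$. By \eqref{comm} the new pair satisfies \eqref{adm} with $F+\frac i2\eta_0$ in place of $F$. Since $X_1+iX_2=T$ and $T^*e=0$, we have
$$\la e,(\nabla_1+i\nabla_2)\eta\ra=(\partial_1+i\partial_2)\eta_0 .$$
Thus $\sigma$ does not change. The function $Y$ becomes $Y+\eta(\cdot,0)$.

For $\MM$ it is enough to show that the derivative of $\MM(J+s\nabla\eta)$ with respect to $s\in\R$ vanishes at $s=0$, for every admissible $J$. The first term in \eqref{M} contributes $-\im\int_\HH\bar F\eta_0$. After an integration by parts, the second term contributes
$$\im\int_\HH\big(\la\nabla_1\eta,J_2\ra+\la J_1,\nabla_2\eta\ra\big)=\im\int_\HH\bar F\eta_0-\im\int_{\partial\HH}\la J_1,\eta\ra .$$
The third term contributes
$$\frac i2\int_{\partial\HH}\big(\la\eta,J_1\ra+\la Y,\nabla_1\eta\ra\big)=\frac i2\int_{\partial\HH}\big(\la\eta,J_1\ra-\la J_1,\eta\ra\big)=\im\int_{\partial\HH}\la J_1,\eta\ra .$$
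The sum is zero.

\hfill$\Box$

Suppose now that $J_2=0$. Write $y=x_2$, and let $f(q,y)$, $p(q,y)$, $\hat\sigma(q,y)$ be the unitary Fourier transforms in $x_1$ of $F$, $J_1$, $\sigma$. Then \eqref{adm} and \eqref{sigma} become
\begin{equation}\label{ode}
\partial_yp=iX_2p-fe,\qquad \hat\sigma=i\Big(\partial_yf+qf-\frac12p_0\Big).
\end{equation}
In particular $p(q,y)=\int_y^\infty e^{i(y-s)X_2}e\,f(q,s)\,ds$. As $X_2$ is bounded on $\ell^1$, the function $p$ is smooth with values in $\ell^1$, and $\|p\|_{\ell^1}\leq C\int|f(q,s)|\,ds$. So we may define
$$a_w(q,y)\equiv f(q,y)-\sum_{n\geq0}p_n(q,y)\,w^{n+1},\qquad 0<|w|\leq1 .$$
For real $q\neq\pm1$ we select a root $w(q)$ of $w+w^{-1}=2q$ as follows. If $|q|>1$, it is the root in $(-1,1)$. If $|q|<1$, it is $q-i\sqrt{1-q^2}$.

\begin{lem}\label{factor}
Let $J$ be admissible with $J_2=0$. If $0<|w|\leq1$ and $w+w^{-1}=2q$, then
\begin{equation}\label{fac1}
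\hat\sigma=i(\partial_y+\nu)a_w,\qquad\nu\equiv\frac{w^{-1}-w}2 .
\end{equation}
Moreover, with $w=w(q)$,
\begin{equation}\label{fac2}
\MM(J)=\int_\R\int_0^\infty\overline{a_{\bar w}}\,a_w\,dy\,dq .
\end{equation}
\end{lem}

\noindent{\bf Proof.}
Write $p[w]=\sum p_nw^{n+1}$. Then $(Tp)[w]=w\,p[w]$ and $(T^*p)[w]=w^{-1}p[w]-p_0$. Since $w=q-\nu$, the first equation in \eqref{ode} gives
$$(\partial_y+\nu)\,p[w]=\frac12p_0-(q-\nu)f .$$
Together with the second equation in \eqref{ode}, this proves \eqref{fac1}.

For $\epsilon>0$ let $R=(q+i\epsilon-X_1)^{-1}$. Define $Y_\epsilon$ as $Y$, with an additional factor $e^{-\epsilon(x_1-s)}$ in the integral. Its Fourier transform is $-iR^*p(q,0)$, and $Y_\epsilon\to Y$ locally uniformly. By Plancherel's theorem,
\begin{equation}\label{planch}
\MM(J)=\lim_{\epsilon\to0}\int_\R\Big(\int_0^\infty|f|^2\,dy-\frac12\la p(q,0),Rp(q,0)\ra\Big)dq .
\end{equation}

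Let $v$ be the root of $v+v^{-1}=2(q+i\epsilon)$ with $|v|<1$. One checks directly that $Re=(2v^{n+1})_{n\geq0}$ and $R^*e=(2\bar v^{\,n+1})_{n\geq0}$. Hence
$$\la e,Rp\ra=2p[v],\qquad\la p,Re\ra=2\,\overline{p[\bar v]} .$$
By \eqref{comm} we have $i[R,X_2]=iR[X_1,X_2]R=\frac12RPR$. Using \eqref{ode} we get
\begin{align*}
\frac12\,\partial_y\la p,Rp\ra&=\frac14\la p,Re\ra\la e,Rp\ra-\frac12\bar f\la e,Rp\ra-\frac12f\la p,Re\ra\\
&=\overline{a_{\bar v}}\,a_v-|f|^2 .
\end{align*}
Integrating in $y$, we see that the expression in brackets in \eqref{planch} equals $\int_0^\infty\overline{a_{\bar v}}\,a_v\,dy$. It is bounded by $C\int|f|^2dy$ uniformly in $\epsilon$, and $v\to w(q)$ as $\epsilon\to0$. So \eqref{fac2} follows by dominated convergence.

\hfill$\Box$

\noindent{\bf Proof of proposition \ref{key}.}
The function
$$\eta(x)=\int_{x_2}^\infty e^{i(x_2-s)X_2}J_2(x_1,s)\,ds$$
belongs to $C_c^\infty(\overline\HH;\ell^2)$ and satisfies $\nabla_2\eta=-J_2$. By lemma \ref{gauge} we may therefore assume that $J_2=0$.

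After the Fourier transform in $x_1$, the resolvent of $H$ has the kernel
$$\frac{\sin(\kappa\min(y,y'))}{\kappa}\,e^{i\kappa\max(y,y')},\qquad\kappa=\sqrt{z-q^2},\quad\im\kappa>0 .$$
Its modulus is at most $\min(y,y')$. By dominated convergence $\Gamma(J)$ exists, and
$$\Gamma(J)=\int_\R\int_0^\infty\overline{\hat\sigma}\,u\,dy\,dq,\qquad -\partial_y^2u+(q^2-1)u=\hat\sigma,\quad u(q,0)=0 .$$
Here $u(q,\cdot)$ decays exponentially if $|q|>1$. If $|q|<1$, it is a multiple of $e^{i\kappa y}$ for large $y$, with $\kappa=\sqrt{1-q^2}$. We compare the inner integral with the one in \eqref{fac2}, for fixed $q$ and $w=w(q)$.

\vspace{0.1cm}

{\em First case: $|q|<1$.}

\noindent Applying \eqref{fac1} to $w$ and to $\bar w$ we obtain
$$\hat\sigma=i(\partial_y+i\kappa)a_w=i(\partial_y-i\kappa)a_{\bar w}.$$
The function $h=(\partial_y-i\kappa)u$ satisfies $-(\partial_y+i\kappa)h=\hat\sigma$. Both $h$ and $a_w$ vanish for large $y$, hence $h=-ia_w$. Since $u(q,0)=0$, an integration by parts gives the exact identity
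$$\int_0^\infty\overline{\hat\sigma}\,u\,dy=i\int_0^\infty\overline{a_{\bar w}}\,h\,dy=\int_0^\infty\overline{a_{\bar w}}\,a_w\,dy .$$

\vspace{0.1cm}

{\em Second case: $|q|>1$.}

\noindent Now $w$ and $\nu$ are real, and $\nu^2=q^2-1$. Since $u(q,0)=0$,
$$\int_0^\infty\overline{\hat\sigma}\,u\,dy=\int_0^\infty\big(|\partial_yu|^2+\nu^2|u|^2\big)dy=\|(\partial_y-\nu)u\|_{L^2_y}^2 .$$
By \eqref{fac1} and an integration by parts, the left side is at most $\|a_w\|_{L^2_y}\|(\partial_y-\nu)u\|_{L^2_y}$. Therefore
$$0\leq\int_0^\infty\overline{\hat\sigma}\,u\,dy\leq\int_0^\infty|a_w|^2\,dy .$$

The proposition follows by integrating in $q$ and using \eqref{fac2}.

\hfill$\Box$

\section{Proof of theorem \ref{main}}

We first construct admissible pairs supported in a given region, on which $\MM$ is triangular. We identify $\R^2$ with $\mathbf C$, and we denote by $U^*$ the reflection of $U$ in $\partial\HH$.

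\begin{prop}\label{volterra}
Let $U\subset\HH$ be a bounded open set, and let $I\subset\partial\HH$ be a nonempty open interval such that $U\cup I\cup U^*$ is a simply connected domain. Then there exist a smooth function $\tau:U\to(-1,1)$ without critical points, a continuous map $\phi:U\to\ell^2$ with $\|\phi\|=1$, and a linear map $F\mapsto J$ defined on $C_c^\infty(U)$, with the following properties. The pair $J$ is admissible and supported in $U\cup I$, and
\begin{equation}\label{tri}
\MM(J)=\la F,(1+\VV)F\ra_{L^2(U)},
\end{equation}
where $\VV$ is the integral operator with kernel
$$\VV(x,x')=\frac i2\,\chi_{\{\tau(x)<\tau(x')\}}\,\la\phi(x),\phi(x')\ra .$$
\end{prop}

\noindent{\bf Proof.}
Let $\Psi$ be a conformal map of the unit disc onto $U\cup I\cup U^*$ with $\Psi(0)\in I$ and $\Psi'(0)>0$. By uniqueness of the Riemann map, $\Psi$ commutes with complex conjugation. So it maps $(-1,1)$ increasingly onto $I$, and the upper half--disc onto $U$. On $U\cup I$ we use the coordinates $(\tau,s)$ given by $x=\Psi(\tau+is)$.

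Put $\nabla_s=\partial_s-i(\partial_sx_1)X_1-i(\partial_sx_2)X_2$. Let $W(\tau,s)$ be the unitary operator that solves $\nabla_sW=0$ with $W(\tau,0)=1$. Given $F\in C_c^\infty(U)$, we set
$$j(\tau,s)=W(\tau,s)\int_{s'>s}W(\tau,s')^*e\;\big(F\,|\Psi'|^2\big)(\tau,s')\,ds',\qquad J_k=j\,\partial_k\tau\quad(k=1,2).$$
The support of $j$ is a compact subset of $U\cup I$. Extended by zero, $J_k$ belongs to $C_c^\infty(\overline\HH;\ell^2)$.

We have $\nabla_sj=-|\Psi'|^2Fe$, and the Jacobian of $\Psi$ is $|\Psi'|^2$. Hence
$$\nabla_1J_2-\nabla_2J_1=(\partial_2\tau)\nabla_1j-(\partial_1\tau)\nabla_2j=-|\Psi'|^{-2}\nabla_sj=Fe,$$
and $J$ is admissible. The product $\la J_1,J_2\ra=\|j\|^2\,\partial_1\tau\,\partial_2\tau$ is real, so the second term in \eqref{M} vanishes.

Finally, put $\phi=e^{-i\Psi(\tau)X_1}W(\tau,s)^*e$. On $I$ we have $x_1=\Psi(\tau)$ and
$$e^{-ix_1X_1}J_1(x_1,0)\,dx_1=\Big(\int\phi\,F\,|\Psi'|^2\,ds\Big)d\tau .$$
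Thus the third term in \eqref{M} is $\la F,\VV F\ra$.

\hfill$\Box$

\noindent{\bf Proof of theorem \ref{main}.}

\vspace{0.1cm}

{\em First step: the phase of the triangular operator.}

\noindent Let $U$ and $\VV$ be as in proposition \ref{volterra}, and let $\epsilon>0$. We claim that there are orthonormal functions $F_1,\dots,F_n\in C_c^\infty(U)$ such that the matrix $M=(\la F_i,(1+\VV)F_j\ra)$ is dissipative and invertible, and
\begin{equation}\label{phaseM}
\Phi(M)>\frac{|U|}4-\epsilon .
\end{equation}

The level sets of $\tau$ have measure zero. Therefore
$$\im\VV=\frac14\Lambda^*\Lambda,\qquad\Lambda F\equiv\int_U\phi F\,dx .$$
In particular $\VV$ is dissipative. Let $m>|U|$ be an integer. Up to a null set, we divide $U$ into $m$ open sets $S_k=\{\tau_{k-1}<\tau<\tau_k\}$ of area $|U|/m$.

Since $\|\phi\|=1$, the compression of $\Lambda^*\Lambda$ to $L^2(S_k)$ has trace $|S_k|$. So we can choose a finite dimensional subspace of $C_c^\infty(S_k)$ such that the compression $V_k$ of $\VV$ to it satisfies
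$$\tr\im V_k\geq\frac{|S_k|}4-\frac\epsilon{2m},\qquad\|V_k\|_2\leq\frac{|S_k|}2<\frac12 .$$
The second bound holds because $|\VV(x,x')|\leq1/2$.

Let $F_1,\dots,F_n$ be the union of orthonormal bases of these subspaces. Then $M$ is block triangular, with diagonal blocks $1+V_k$. By lemma \ref{matrix},
$$\Phi(M)=\sum_k\Phi(1+V_k)\geq\frac{|U|}4-\frac\epsilon2-\frac{|U|^2}{4m}.$$
This gives \eqref{phaseM} when $m$ is large.

\vspace{0.1cm}

{\em Second step: the case $K=\overline U$ with $|K|=|U|$.}

\noindent Let $\sigma_j$ be the multiplier \eqref{sigma} of the pair associated with $F_j$. It is supported in $K$ and depends linearly on $F_j$. By proposition \ref{key}, \eqref{tri} and polarization, there is a matrix $D\geq0$ such that
$$G(z)\to M-D\quad\hbox{as } z\to1,\ \im z>0 .$$
Choose $\beta>0$ so small that $\beta+M$ is invertible and still satisfies \eqref{phaseM}. By \eqref{inv} and lemma \ref{matrix},
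$$\Phi(\beta+G(z))\geq\Phi(\beta+G(z)+D)\to\Phi(\beta+M)\quad\hbox{as }z\to1 .$$
Proposition \ref{rank} then shows that $\pi\xi_{\HH\setminus K}\geq|K|/4-\epsilon$ a.e. in a neighbourhood of $E=1$.

By scaling, $\xi_{\HH\setminus\lambda K}(E)=\xi_{\HH\setminus K}(\lambda^2E)$, and the hypotheses on $U$ are invariant under dilations. Hence, for all $E_0>0$ and $\epsilon>0$,
$$\pi\,\xi_{\HH\setminus K}\geq\frac{|K|E_0}4-\epsilon\quad\hbox{a.e. in a neighbourhood of }E_0 .$$
This proves \eqref{polya} at every Lebesgue point $E_0$ of $\xi_{\HH\setminus K}$. As \eqref{defxi} holds for all $t>0$, we also get
\begin{equation}\label{inL}
Z_{\HH\setminus K}(t)-\frac{|K|}{4\pi t^2}\in\LL .
\end{equation}

\vspace{0.1cm}

{\em Third step: the general case.}

\noindent Choose $R>0$ with $K\subset\{|x_1|\leq R\}$, and put $C=K\cup([-R,R]\times\{0\})$. This set is connected, being the image of $K\cup\partial\HH$ under the nearest point projection onto $\{|x_1|\leq R\}$. Let $K_j$ be the union of the closed dyadic squares of side $2^{-j}$ that lie in $\overline\HH$ and meet $C$. The sets $K_j$ decrease to $C$.

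Call two of these squares adjacent if they share a side. All the dyadic squares in $\overline\HH$ of this size that contain a given point of $C$ belong to the family, and they lie in one component of the adjacency graph. Since $C$ is connected, the graph is connected.

Fix a spanning tree of the graph. Let $U$ be the union of the open squares and of the open sides that correspond to the edges of the tree. Let $I$ be the open lower side of one square resting on $\partial\HH$. Then $U\cup I\cup U^*$ consists of open squares glued along a tree, so it is a simply connected domain. Moreover $K_j=\overline U$ and $|K_j|=|U|$. By the second step, \eqref{inL} holds for $K_j$.

A loop contained in $\HH\setminus K$ is compact, so it avoids $K_j$ for large $j$. By \eqref{fk}, \eqref{loc} and dominated convergence, $Z_{\HH\setminus K_j}(t)\to Z_{\HH\setminus K}(t)$. Also $|K_j|\to|K|$. Thus \eqref{inL} holds for every $K$ as in the theorem, and \eqref{polya} follows from \eqref{crit}.

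\hfill$\Box$

\section{Proof of theorem \ref{per}}

By the method of images, $p_\HH(t,x)=g(x_2)$, where
\begin{equation}\label{image}
g(y)=\frac{1-e^{-y^2/t}}{4\pi t}\ \hbox{ for }y>0,\qquad g(y)=0\ \hbox{ for }y\leq0 .
\end{equation}
We have to show that
$$Q_\Omega(t)\equiv\frac1t\int_\Pi(p_\HH-p_\Omega)\,dx-\frac{A}{4\pi t^2}\in\LL .$$

\vspace{0.1cm}

{\em First step: vertical translations.}

\noindent For every real $d$ we have $\int(g(y)-g(y-d))\,dy=d/4\pi t$. A translation of $\Omega$ by $(0,d)$ therefore increases each of the two terms in the difference $Q_\Omega$ by $\ell d/4\pi t^2$. So $Q_\Omega$ is invariant under vertical translations. This gives the case of equality, and it allows us to assume that
$$\{x_2>R\}\subset\Omega\subset\{x_2>1\}$$
with a new value of $R$.

\vspace{0.1cm}

{\em Second step: truncation.}

\noindent Let $B_n=[0,n\ell]\times[0,R]$, and let $K_n$ be the union of $B_n\setminus\Omega$ and the two vertical sides of $B_n$. Then $|K_n|=nA$.

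The nearest point projection onto $B_n$ maps the connected set $\R^2\setminus\Omega$ into $K_n$. The image contains $B_n\setminus\Omega$, and in particular the lower side of $B_n$. Hence $K_n$ is connected and meets $\partial\HH$. So \eqref{inL} holds for $K_n$.

The sets $\Omega$ and $\HH\setminus K_n$ differ only within $\{x_1\notin(0,n\ell),\ 0\leq x_2\leq R\}$. By \eqref{loc},
$$\int_{0<x_1<n\ell}|p_\Omega-p_{\HH\setminus K_n}|\,dx+\int_{x_1\notin(0,n\ell)}|p_\HH-p_{\HH\setminus K_n}|\,dx\leq C(t,R)$$
uniformly in $n$. Using the periodicity of $p_\HH-p_\Omega$ we conclude that
$$Q_\Omega(t)=\lim_{n\to\infty}\frac1n\Big(Z_{\HH\setminus K_n}(t)-\frac{|K_n|}{4\pi t^2}\Big)\in\LL .$$

\hfill$\Box$

\noindent{\bf Proof of corollary \ref{grating}.}
Let $\Omega_2$ be the component of $\R^2\setminus\OO$ that contains a lower half--plane. Let $\Omega_1$ be the union of the other components.

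The set $\Omega_1$ contains an upper half--plane. Otherwise some simple polygonal line, vertical outside a bounded set, would run from $x_2=-\infty$ to $x_2=+\infty$ without meeting $\OO$. By periodicity $\OO$ would have points on both sides of it, which is impossible since $\OO$ is connected.

The union of $\OO$ with any family of components of its complement is connected. So theorem \ref{per} applies to $\Omega_1$ and to the reflection $\Omega_2^*$. The two values of $A$ add up to $|\OO\cap\Pi|$, and $p_{\R^2\setminus\OO}=p_{\Omega_1}+p_{\Omega_2}$. It remains to observe that, by \eqref{image},
$$\frac1t\int_\Pi(p_{\R^2}-p_\HH-p_{\HH^*})\,dx=\frac{\ell}{4\sqrt\pi\,t^{3/2}}=\int_0^\infty e^{-tE}\,\frac{\ell\sqrt E}{2\pi}\,dE .$$
If $\OO$ is a strip, both applications of theorem \ref{per} are equalities.

\hfill$\Box$

\section{Proof of theorem \ref{gen}}

Suppose that $\Omega$ and $\HH$ coincide outside the square $B=(-R,R)^2$, and let $\ell>2R$. Let $\Omega_\ell$ be the periodic open set that agrees with $\Omega$ on $\overline\Pi$.

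The set $\overline\Pi\setminus\Omega$ is the image of $\R^2\setminus\Omega$ under the nearest point projection onto $\overline\Pi$, so it is connected. Its consecutive translates intersect. Hence $\R^2\setminus\Omega_\ell$ is connected, and theorem \ref{per} gives
\begin{equation}\label{last}
\frac1t\int_\Pi(p_\HH-p_{\Omega_\ell})\,dx-\frac{A(\Omega)}{4\pi t^2}\in\LL .
\end{equation}

By \eqref{loc}, $p_{\Omega_\ell}\to p_\Omega$ pointwise as $\ell\to\infty$. For $x\in\Pi$, the nearest periodic translate of $B$ is $B$ itself. Therefore
$$|p_\HH-p_{\Omega_\ell}|(t,x)\leq Ct^{-1}e^{-c\,{\rm dist}(x,B)^2/t}\qquad\forall x\in\Pi .$$
By dominated convergence, the function in \eqref{last} tends to $Z_\Omega(t)-A(\Omega)/4\pi t^2$. This limit belongs to $\LL$, and the theorem follows from \eqref{crit}.

\hfill$\Box$

\section{Appendix I}

Here we prove the elementary properties of $\Phi$ that were used above.

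\begin{lem}\label{matrix}
The function $\Phi$ is continuous on the set of invertible dissipative matrices, and $e^{i\Phi(M)}=\det M/|\det M|$. Moreover:
\begin{enumerate}
\item if $M$ is dissipative, $D\geq0$, and $M+sD$ is invertible for $0\leq s\leq1$, then $\Phi(M)\geq\Phi(M+D)$;
\item if $V$ is dissipative and $\|V\|_2\leq1/2$, then $\Phi(1+V)\geq\tr\im V-\|V\|_2^2$.
\end{enumerate}
\end{lem}

\noindent{\bf Proof.}
The eigenvalues of an invertible dissipative matrix lie in $\{\im\lambda\geq0\}\setminus\{0\}$, where $\arg$ is continuous. This gives the first sentence.

If $N$ is invertible and dissipative, then $\im(N^{-1})=-N^{-1}(\im N)(N^{-1})^*\leq0$. Hence
$$\frac d{ds}\Phi(M+sD)=\im\tr\big(D(M+sD)^{-1}\big)\leq0,$$
which proves (1).

For (2), let $\lambda_j$ be the eigenvalues of $V$. We have $|\log(1+\lambda)-\lambda|\leq|\lambda|^2$ for $|\lambda|\leq1/2$, and $\sum|\lambda_j|^2\leq\|V\|_2^2$ by Schur's inequality. It remains to take imaginary parts and sum over $j$.

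\hfill$\Box$

\section{Appendix II}

For completeness we recall why \eqref{defxi} holds with no regularity assumption on $\Omega$. Extend the semigroups by zero to $L^2(\R^2)$, and put $D_t=e^{-tH}-e^{-tH_\Omega}$.

Only Brownian paths that visit a fixed disc contribute to the kernel of $D_t$. Distinguishing whether the visit occurs before or after time $t/2$, we get
$$|D_t(x,x')|\leq C(e^{-c|x|^2}+e^{-c|x'|^2}),$$
with constants depending on $t$. The kernel is also bounded by the free heat kernel. Together these bounds give Gaussian decay in $(x,x')$.

Now write $D_{2t}=e^{-tH}D_t+D_te^{-tH_\Omega}$. Inserting the weight $1+|x|^2$ and its inverse turns each term into a product of two Hilbert--Schmidt operators. Hence $D_{2t}$ is trace class, and
$$\tr D_{2t}=\int(p_\HH-p_\Omega)(2t,x)\,dx .$$

The operators $B_0=e^{-H}$ and $B=e^{-H_\Omega}$ have spectrum in $[0,1]$, and their difference is trace class. By Krein's theorem (\cite[Chapter 8]{ya}) there is a real function $\eta\in L^1(0,1)$ such that
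$$\tr(B_0^n-B^n)=n\int_0^1s^{n-1}\eta(s)\,ds,\qquad n=1,2,\dots$$
Then \eqref{defxi} holds with $\xi_\Omega(E)=\eta(e^{-E})$.

\end{document}
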